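# Smooth totients, Carmichael numbers and the iterates of Euler's function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a bilinear estimate for shifted primes whose saving can be as large as $\exp((\log x)^c)$. Together with the recently established zero-free half-plane for Dirichlet $L$-functions, it shows that the Banks–Friedlander–Pomerance–Shparlinski bound for smooth totients is sharp in a wide range, and proves Erdős's conjecture that there are $x^{1-o(1)}$ Carmichael numbers up to $x$. Using only classical zero-free regions, we also prove the Erdős–Granville–Pomerance–Spiro conjecture on the number of iterations of $\varphi$ needed to reach $1$.

## 1. Introduction

Write $P^+(n)$ for the largest prime factor of $n$ and $\log_k$ for the iterated logarithm. Let $\Phi(x,y)$ count the $n\le x$ with $P^+(\varphi(n))\le y$. Banks, Friedlander, Pomerance and Shparlinski [BFPS] proved
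$$\Phi(x,y)\le x\exp\bigl(-u(\log_2u+\log_3u+o(1))\bigr)\tag{1}$$
for $y\ge(\log_2x)^{1+\epsilon}$ and $u=\log x/\log y\to\infty$. They suggested that equality may hold. The obstacle is our knowledge of the large prime factors of $p-1$.

Two older conjectures meet the same obstacle. Erdős [E] conjectured that the number $C(x)$ of Carmichael numbers up to $x$ is $x^{1-o(1)}$. Erdős, Granville, Pomerance and Spiro [EGPS] conjectured that the number $I(n)$ of iterations of $\varphi$ taking $n$ to $1$ has normal order $c\log n$. They proved this under a form of the Elliott–Halberstam conjecture.

### Previous results

Baker and Harman [BH] found many primes with $P^+(p-1)\le p^{0.2961}$, and Lichtman [Li] reached $0.2844$. In 2026 OpenAI reached every fixed positive exponent [O1] and proved the Poisson–Dirichlet law for $p-1$ [O2]. The Type II estimate in [O2] saves a fixed power of $\log x$, and the smoothness exponent stays fixed. Lamzouri [La] had obtained a conditional asymptotic for $\Phi(x,y)$ with $u$ bounded, whose hypothesis [O2] supplies.

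The lower bound for $C(x)$ went from $x^{2/7}$ [AGP] to $x^{1/3}$ [Ha] and $x^{0.3389}$ [Li]. The exponent in that method is limited by a level of distribution, for which even the generalized Riemann hypothesis gives only $1/2$.

### New results

Throughout, $\delta=1/200$. Theorems 1–3 use the following theorem from the recent preprint [O3].

> **(Z)** No Dirichlet $L$-function has a zero with $\Re s>7/8$.

Theorems 1 and 2 need only its consequence that there are no Landau–Siegel zeros, for which see also [G]. The remaining results do not need (Z). No result of [O1] or [O2] is used.

**Theorem 1.** Let $\pi^*(x,y)$ count the primes with $x/2<p-1\le x$ and $P^+(p-1)\le y$. If $v=\log x/\log y\to\infty$ and $v\le(\log x)^\delta$, then
$$\pi^*(x,y)\ge\frac{x}{\log x}\exp\Bigl(-v\Bigl(\log v+\log_2v-1+o(1)+O\Bigl(\frac{(\log v)^2}{\log_2x}\Bigr)\Bigr)\Bigr).$$

In particular, $P^+(p-1)\le\exp(O((\log p)^{1-\delta}))$ infinitely often.

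**Theorem 2.** If $y\ge\exp((\log_2x)^{200})$ and $u\to\infty$, then
$$\Phi(x,y)=x\exp\Bigl(-u\Bigl(\log_2u+\log_3u+o(1)+O\Bigl(\frac{(\log_2u)^2}{\log_2y}\Bigr)\Bigr)\Bigr).$$
Thus equality holds in (1) whenever $\log_2y/(\log_3x)^2\to\infty$, and in particular for $y\ge\exp((\log x)^\epsilon)$.

**Theorem 3.** For all large $x$,
$$C(x)\ge x^{1-(\log_2x)^{-\delta}}.$$
Indeed, this many Carmichael numbers up to $x$ share a single value of $\varphi$.

For comparison, Erdős [E] proved $C(x)\le x^{1-c\log_3x/\log_2x}$.

**Theorem 4.** There is a constant $c_\varphi>0$ such that
$$\sum_{n\le x}\bigl(I(n)-c_\varphi\log n\bigr)^2\ll x(\log x)^{2-\delta/3}.$$
Hence $I(n)$ has normal order $c_\varphi\log n$.

On the way we prove two distribution results.

**Theorem 5.** There is a set $\mathcal E=\mathcal E(x)$, with $\sum_{q\in\mathcal E}1/q\ll_A(\log x)^{-A}$ for every $A$, such that
$$\vartheta(x;q,1)=\frac{x}{\varphi(q)}\bigl(1+O((\log x)^{-\delta})\bigr)$$
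for all $q\le x\exp(-(\log x)^{1-\delta})$ outside $\mathcal E$. With (Z), $\sum_{q\in\mathcal E}1/q\ll\exp(-c(\log_2x)^2)$ for some $c>0$.

**Corollary 6.** Let $u\ge1$ and $|F|\le1$, and suppose $F(\ell n)=F(n)$ for all $n$ and all primes $\ell\le x^{1/u}$. Then
$$\frac1{\pi(x)}\sum_{p\le x}F(p-1)=\frac1x\sum_{n\le x}F(n)+O\bigl(u^2(\log x)^{-\delta}\bigr).$$

The recent preprint [TC] also treats multiplicative functions at shifted primes, and primes in a fixed class for almost all moduli. I therefore claim no priority for the qualitative content of Theorem 5 and Corollary 6. To my knowledge, Theorems 1–4 are new. We do not prove equality in (1) throughout the range of [BFPS].

### Method

From [O2] we take the determinant equation, its lift by an auxiliary product of primes, and the division into major and minor arcs. The use of high traces goes back to Helfgott and Radziwiłł [HR]. The major arcs use an idea of Matomäki and Radziwiłł [MR].

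The new idea is to give each multiplier one prime factor far larger than the whole auxiliary product. Locally, the operator to be bounded then becomes a random principal submatrix of a well-behaved dense matrix. The matrix Chernoff inequality replaces the combinatorics of closed walks, and it allows the number of small prime factors to grow like a power of $\log x$.

We use freely the upper-bound sieve and fundamental lemma [FI], and standard facts about characters, exponential sums and Dirichlet polynomials [IK, MV].

## 2. The main estimate

Let $x$ be large and $L=\log x$. The letters $p,\ell$ denote primes, and $m\sim M$ means $M<m\le2M$. Put
$$\eta=\tfrac1{14},\quad J=\lfloor L^\eta\rfloor,\quad Z=\exp(L^{3\eta}),\quad R=Z^3,\quad w=\exp(L^{6\eta}).$$
Let $\mathcal Q$ and $\mathcal P$ be the sets of primes in $(\exp L^\eta,\exp L^{2\eta}]$ and $(\exp L^{4\eta},\exp L^{5\eta}]$ respectively. Each has reciprocal sum $\eta\log L+o(1)$.

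Let $\mathcal Q_j$ be the set of products of $j$ distinct primes of $\mathcal Q$, and let $G_j=\sum_{D\in\mathcal Q_j}1/D$. For $1\le j\le J$, the elements of $\mathcal Q_j$ are at most $Z$, and
$$G_{j-1}\le jG_j,\qquad 1/Z\le1/j!\le G_j\le L.\tag{2}$$

Let $g$ be an integer with $1\le g\le L^{\eta/10}$. All estimates are uniform in $g$. Put $\mathcal A=\{pa_0:p\in\mathcal P,\ a_0\in\mathcal Q_g\}$, and let $\mathcal S$ be the set of positive multiples of elements of $\mathcal A$.

An integer is *rough* if it has no prime factor $\le w$. Let $1_w$ be the indicator of the rough integers, and put
$$V=\prod_{\ell\le w}(1-1/\ell),\quad \Lambda^\sharp=1_w/V,\quad \vartheta(n)=1_{n\text{ prime}}\log n,\quad \Delta=\vartheta-\Lambda^\sharp.$$

A character of modulus at most $R$ is *exceptional* if its $L$-function has a real zero exceeding $1-L^{-0.7}$. By the Landau–Page theorem, all such characters are induced by one primitive real character. Let $q_1$ be its conductor, or $\infty$ if there is none. Siegel's theorem gives $q_1\gg_AL^A$, and (Z) gives $q_1=\infty$. Put
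$$\Theta=L^{-\eta g/5}+q_1^{-1/4},\qquad\text{so that }\Theta\ge\exp(-L^{\eta/9}).$$

**Proposition 7.** Uniformly for $x'\le x$,
$$\sum_{q\le x}\Bigl|\sum_{k\in\mathcal S,\ qk\le x'}\Delta(qk+1)\Bigr|\ll xL^{O(1)}\Theta.$$

A *block* is a nonempty set $\{pa_0\in\mathcal A:p\sim P,\ a_0\sim K_0\}$. Put $K=PK_0$, so that its elements lie in $(K,4K]$. We have $K_0\le Z=P^{o(1)}$ and $K=w^{o(1)}$. For coefficients $|\gamma_a|\le1$ supported on a block, define
$$\|f\|_\gamma^2=\sum_{h\le x/K}\Bigl|\sum_a\gamma_af(ah+1)\Bigr|^2.$$

**Proposition 8.** Let $M,N\ge x^{1/10}$ and $X=MN\le5x$. Let $\alpha_m=\mu(m)1_w(m)1_{m\sim M}$ and $|\beta_n|\le1_w(n)1_{n\sim N}$. Then $f=\alpha*\beta$ satisfies $\|f\|_\gamma^2\ll KXL^3\Theta^2$.

We begin its proof here. Shiu's theorem [S] gives, for $a\in\mathcal A$ and $x^{1/5}\le Y\le20x$,
$$\sum_{n\le Y,\ n\equiv n_0\ (a)}1_w(n)\tau(n)^2\ll YL^3/a.\tag{3}$$
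Extend the sum to all $h\ge1$ and expand the square. There are $O(K^2\exp(-L^\eta))$ pairs $a,b$ with a common factor, and by (3) their contribution is acceptable. The coprime pairs contribute $\mathcal B(1_{\{0\}})$, where
$$\mathcal B(\psi)=\sum_{(a,b)=1}\gamma_a\bar\gamma_b\sum_{u,u'}f(u)\overline{f(u')}\,\psi(\Xi),\qquad\Xi=b(u-1)-a(u'-1).$$
Here and in §§4–5, $u$ and $u'$ are integer variables.

Let $c_q$ denote the Ramanujan sum, and put
$$H=\lfloor P/R^3\rfloor,\quad\phi(t)=\frac1H\Bigl(1-\frac{|t|}H\Bigr)_+,\quad\mathfrak m(n)=\phi(n)\sum_{q\le R}c_q(n),\quad\kappa=1_{\{0\}}-\mathfrak m.$$
The kernel $\kappa$ is real, even and supported on $|n|<H$, and $|\mathfrak m|\le P^{-1+o(1)}$. The Fourier transform of $\mathfrak m$ is the sum of the translates of $(\sin\pi H\xi/H\sin\pi\xi)^2$ by the Farey fractions of order $R$. Hence
$$\hat\kappa(\xi)\ll1,\qquad\hat\kappa(\xi)\ll1/R\quad\text{if }|\xi-j/q|\le R^2/P\text{ for some }j\text{ and some }q\le R.\tag{4}$$

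Put $\mathfrak d=\binom Jg$, so that $L^{4\eta g/5}\le\mathfrak d\le Z$. Proposition 8 follows from the two estimates
$$\mathcal B(\kappa)\ll KXL^2\mathfrak d^{-1/2},\tag{5}$$
$$\mathcal B(\mathfrak m)\ll KX(L^3q_1^{-1/2}+Z^{-1}),\tag{6}$$
proved in §4 and §5.

## 3. Random principal submatrices

The following lemma is a block version of a type of estimate due to Rudelson and Vershynin [RV]. Matrix norms are operator norms.

**Lemma 9.** Let $A$ be a Hermitian $n\times n$ matrix. Suppose its indices are partitioned into classes, and $A$ vanishes on pairs of indices from the same class. For each class $i$, let $\Pi_i$ be a random coordinate projection supported on that class. Assume the $\Pi_i$ are independent, take values in a family $\mathcal F$, and satisfy $\|\mathbb E\Pi_i\|\le1/P$. Suppose that
$$\|A\|\le PB,\qquad\|A\varpi\|\le\sqrt P\,B,\qquad\|\varpi'A\varpi\|\le B\qquad(\varpi,\varpi'\in\mathcal F).\tag{7}$$
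Then $\Pi=\sum_i\Pi_i$ satisfies, for $t\ge e^2$ and $k\ge1$,
$$\mathbb E\|\Pi A\Pi\|^k\le(4B)^k\bigl(t^k+n(|\mathcal F|+2)e^{-t}P^k\bigr).$$

*Proof.* We use the matrix Chernoff inequality [T, Theorem 1.1] in the following form. If $X_i$ are independent positive semidefinite $n\times n$ matrices with $\|X_i\|\le\rho$ and $\|\sum\mathbb EX_i\|\le\rho$, then $\mathbb P(\|\sum X_i\|\ge t\rho)\le n(e/t)^t$. Taking $X_i=C^*\Pi_iC$ gives:

(∗) If $\|C\|^2\le P\rho$ and $\|\varpi C\|^2\le\rho$ for all $\varpi\in\mathcal F$, then $\|\Pi C\|^2\le t\rho$ except with probability at most $ne^{-t}$.

Let $\Pi'$ be an independent copy of $\Pi$. Apply (∗) with $\Pi'$ to $C=A$ and to each $C=A\varpi$. Outside the exceptional events, $\|A\Pi'\|^2\le tPB^2$ and $\|\varpi A\Pi'\|^2\le tB^2$ for all $\varpi$. Now apply (∗) with $\Pi$ to $C=A\Pi'$. We get $\|\Pi A\Pi'\|\le tB$ except with probability at most $n(|\mathcal F|+2)e^{-t}$. Also, $\|\Pi A\Pi'\|\le PB$ always.

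Finally, let $T$ be a uniformly random set of classes and put $\Pi_T=\sum_{i\in T}\Pi_i$. Then $\Pi A\Pi=4\,\mathbb E_T\,\Pi_TA\Pi_{T^c}$. For fixed $T$ the two projections are independent, so Jensen's inequality gives $\mathbb E\|\Pi A\Pi\|^k\le4^k\,\mathbb E\|\Pi A\Pi'\|^k$. ∎

## 4. Minor arcs: proof of (5)

We use only that $\alpha$ and $\beta$ are bounded by $1$ and supported on rough integers. So we may assume $M\le N$.

### 4.1. Lifting

Write $u=mn$ and $u'=rs$, with $m,r\sim M$ and $n,s\sim N$. Write $b=pb_0$ and $a=p'a_0$. In a nonzero term, $|bmn-ars|\le4K<w$. Moreover $bmn\ne ars$, since $p'\nmid bmn$. Roughness therefore forces $(m,s)=(r,n)=1$.

Let $G(a_0b_0)$ be the sum of $1/D$ over the $D\in\mathcal Q_{J-g}$ coprime to $a_0b_0$. By (2),
$$G(a_0b_0)\ge(1-2gJe^{-L^\eta})G_{J-g}\ge G_{J-g}/2.$$
Insert $1=\sum_D1/(D\,G(a_0b_0))$ into $\mathcal B(\kappa)$, and put
$$E=Db_0,\quad E'=Da_0,\quad\mathbf v=(Epm,s),\quad\mathbf v'=(E'p'r,n).$$
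Then $\det(\mathbf v,\mathbf v')-Ep+E'p'=D\,\Xi$.

A *vertex* is a triple $(\mathbf v,E,p)$ with $E\in\mathcal Q_J$, $p\in\mathcal P\cap(P,2P]$ and $\mathbf v=(Epm,s)$, where $m\sim M$ and $s\sim N$ are coprime. Put $F(\mathbf v,E,p)=\alpha_m\bar\beta_s/\sqrt E$. Then $\sum|F|^2\ll PXG_J$.

If $p\ne p'$ and $D=(E,E')\in\mathcal Q_{J-g}$, recover $a$ and $b$ from the formulas above and put
$$\omega=\omega(E,p;E',p')=\gamma_a\bar\gamma_b\,\frac{\sqrt{a_0b_0}}{K_0}\,\frac{G_{J-g}}{G(a_0b_0)}.$$
Otherwise put $\omega=0$. Then $|\omega|\le4$, and $\mathcal B(\kappa)=K_0\Sigma/G_{J-g}$, where
$$\Sigma=\sum F(\mathbf v,E,p)\overline{F(\mathbf v',E',p')}\;\omega\;\kappa\Bigl(\frac{\det(\mathbf v,\mathbf v')-Ep+E'p'}D\Bigr)$$
is a sum over pairs of vertices. Since $\mathfrak d\,G_J\le G_{J-g}G_g$, it suffices by (2) to prove
$$\Sigma\ll PXG_JL\sqrt{\mathfrak d}+XP^{4/5}.\tag{8}$$

### 4.2. Windows

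In a nonzero term, $\log(v_1/v_2)$ and $\log(v_1'/v_2')$ differ by at most $\theta=4/X$. Define the triangular *window*
$$W_j=\{0<v_2\le2N,\ \ e^{(j-1)\theta}\le v_1/v_2\le e^{(j+2)\theta}\}.$$
Assign each term to the $j$ for which $e^{j\theta}\le v_1/v_2<e^{(j+1)\theta}$. Both of its vertices then lie in $W_j$. Every point lies in at most four windows. We consider only windows containing a vertex.

Put $\sigma=e^{j\theta}$ and $S=\sigma N/M$. The area of $W_j$ is $\asymp S$, and $S\asymp EP$ for each vertex in it. Thus $P\ll S\ll ZP$. Distinct fractions $m/s$ are $1/(4N^2)$-spaced, so a window contains $O(1)$ vertices for each $(E,p)$, and $O(ZP)$ in all.

Use the Euclidean norm
$$|\mathbf v|^2=(v_2/N)^2+((v_1-\sigma v_2)N/S)^2.$$
In this norm $W_j$ is bounded and $\mathbb Z^2$ has covolume $1/S$. Choose a reduced basis $\mathbf e,\mathbf e'$ of determinant $1$, with $\lambda=|\mathbf e|\le|\mathbf e'|\asymp1/(S\lambda)$. A point $\mathbf v=z_1\mathbf e+z_2\mathbf e'$ of $W_j$ satisfies
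$$|z_1|\ll1/\lambda,\qquad|z_2|=|\det(\mathbf e,\mathbf v)|\ll S\lambda\ll1/\lambda.\tag{9}$$
Call the window *thin* if $\lambda<\lambda_0=P^{-3/4}$, and *regular* otherwise.

### 4.3. Thin windows

In a thin window, $|e_2|\le\lambda_0N$ and $|e_1-\sigma e_2|\le\lambda_0\sigma/M<1$. So $e_2\ne0$, and we may take $e_2>0$. Then
$$e_1/(\sigma e_2)=1+O(\lambda_0/(Me_2)).$$
It follows that $0<e_1\ll ZP(M/N)e_2$, and that $\mathbf e$ determines $j$ up to $O(\lambda_0N/e_2)$ choices. Summing over $\mathbf e$, the number of thin windows is $O(ZPX\lambda_0^2)=O(ZXP^{-1/2})$.

In each window, the part $\mathfrak m$ of the kernel contributes at most $P^{1+o(1)}$. The part $1_{\{0\}}$ requires $\det(\mathbf v,\mathbf v')=Ep-E'p'$. Put $i=\det(\mathbf e,\mathbf v)$ and $i'=\det(\mathbf e,\mathbf v')$. Both are $O(ZP^{1/4})$ by (9). The first coordinate of the identity $\det(\mathbf v,\mathbf v')\mathbf e=i'\mathbf v-i\mathbf v'$ gives
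$$Ep(e_1-i'm)=E'p'(e_1-ir).$$

Suppose $e_1=i'm$. Then $m$ divides $i=e_1s-e_2Epm$, so $i=0$, and therefore $e_1=ir=0$. This is impossible. Thus $p'$ divides the nonzero integer $e_1-i'm$.

Given the first vertex and $i'$, there are therefore $O(L)$ choices of $p'$, and $O(Z)$ second vertices for each. So each thin window contributes at most $P^{5/4+o(1)}$. Their total is at most $XP^{3/4+o(1)}$, which is acceptable in (8).

### 4.4. The matrix of a regular window

The *shape* $\Omega$ of a regular window is the set of coordinate vectors $z=(z_1,z_2)$ of its lattice points. We have $0\notin\Omega$. By (9),
$$\Omega\subset[-Y_1,Y_1]\times[-Y_2,Y_2],\qquad1\le Y_1,Y_2\ll P^{3/4},\qquad Y_1Y_2\ll ZP.$$
A shape is cut out of the grid $\mathbb Z^2\cap[-P,P]^2$ by three half-planes. Hence there are $O(P^{12})$ shapes.

Let $S_\Omega\ll ZP$ be the area of the convex hull of $\Omega$. By Pick's theorem, with the collinear case treated trivially,
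$$\text{a coset of a sublattice of index }I\text{ has }O(S_\Omega/I+P^{3/4})\text{ points in }\Omega.\tag{10}$$

For $\nu\in\mathbb Z^2$ and squarefree $d$ with $\gcd(\nu_1,\nu_2,d)=1$, put
$$\Gamma_d=\{z\in\mathbb Z^2:\nu\cdot z\equiv0\pmod d\}.$$
This lattice has index $d$. If the gcd exceeds $1$, put $\Gamma_d=\emptyset$.

Take as indices the triples $(z,E,p)$ with $z\in\Omega$, $p\in\mathcal P\cap(P,2P]$, $E\in\mathcal Q_J$ and $S_\Omega\le C_0EP$. The absolute constant $C_0$ is chosen so that all vertices of the window are included. There are at most $P^{2+o(1)}$ indices. Let $A=A(\Omega,\nu)$ be the Hermitian matrix with entries
$$1_{z\in\Gamma_E}\,1_{z'\in\Gamma_{E'}}\;\omega\;\kappa\Bigl(\frac{\det(z,z')-Ep+E'p'}D\Bigr).$$
The argument of $\kappa$ is an integer because $z,z'\in\Gamma_D$. Let $\Pi$ be the projection onto the indices with $z\in\Gamma_p$.

For an actual window take $\nu=(e_1,e_1')$, so that $v_1=\nu\cdot z$. Its contribution to $\Sigma$ is then at most
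$$\|\Pi A\Pi\|\sum_{\text{vertices in }W_j}|F|^2.\tag{11}$$

Let $\mathcal F$ consist of $0$ and the projections onto the indices with a given prime $p$ and with $z$ on a given line through the origin modulo $p$. Then $|\mathcal F|\ll P^2$.

**Lemma 10.** For every shape $\Omega$ and every $\nu$, the bounds (7) hold with $B\ll\sqrt{\mathfrak d}$.

*Proof.* *The first bound.* Fix $E$ and $E'$. Imposing $p\ne p'$ removes a block diagonal, which at most doubles the norm. Apart from this condition and bounded diagonal factors, the $(E,E')$ part of $A$ is a submatrix of the operator on $\ell^2((\Omega\cap\Gamma_D)\times\mathbb Z)$ with kernel $\kappa(\det(z,z')/D-b+a)$. By Fourier transformation in the last variable, that operator has norm
$$\sup_\xi|\hat\kappa(\xi)|\,\bigl\|\bigl(e(\xi\det(z,z')/D)\bigr)_{z,z'}\bigr\|\le\sup_\xi|\hat\kappa(\xi)|\,\|U_\xi\|^2,$$
where $U_\xi=(e(\xi ij/D))_{|i|\le Y_1,|j|\le Y_2}$. The inequality holds because, after permuting columns, the first matrix is a submatrix of $U_\xi\otimes U_\xi^*$.

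Choose a reduced fraction $j/q$ with $q\le P/R$ and $|\xi/D-j/q|\le R/(qP)$. If $q>R$, Vinogradov's bilinear estimate gives
$$\|U_\xi\|^2\ll(Y_1Y_2/q+Y_1+Y_2+q)L\ll ZPL/R.$$
If $q\le R$, then (4) gives $\hat\kappa(\xi)\ll1/R$, while trivially $\|U_\xi\|^2\ll ZP$. There are at most $Z$ values of $E$. Hence $\|A\|\ll Z^2PL/R\le P$.

*The other bounds.* Write $A=A_0-A_1$ according to $\kappa=1_{\{0\}}-\mathfrak m$. The entries of $A_1$ are at most $P^{-1+o(1)}$ in absolute value. By (10), each $\varpi\in\mathcal F$ has rank at most $P^{3/4+o(1)}$. The Hilbert–Schmidt norm therefore gives $\|A_1\varpi\|\le\sqrt P$ and $\|\varpi'A_1\varpi\|\le1$.

A nonzero entry of $A_0$ requires
$$\det(z,z')=Ep-E'p',\qquad p\ne p'.\tag{12}$$
Fix a row $(z,E,p)$, a prime $p'$, and a line modulo $p'$. The congruence $\det(z,z')\equiv Ep\not\equiv0\pmod{p'}$ has at most one solution on that line. Since $Y_1,Y_2<p'/2$, this determines $z'$, and then (12) determines $E'$. Thus **each row of $A_0\varpi$ has at most one nonzero entry.** By symmetry, $\varpi'A_0\varpi$ has at most one in each row and column, so its norm is $O(1)$.

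The columns of $A_0\varpi$ are orthogonal, so it remains to show that each has $O(P\mathfrak d)$ nonzero entries. Fix $(z',E',p')$. There are $\mathfrak d$ choices of $D$ and $O(K_0)$ choices of $b_0$, and these fix $E$. By (12),
$$z\in\Gamma_E,\qquad\det(z,z')/D\equiv-p'a_0\pmod{b_0}.$$
The right side is a unit modulo $b_0$. So the solutions, if any, form a coset of a lattice of index $Eb_0$. By (10) and $S_\Omega\le C_0EP$, there are $O(P/K_0)$ of them in $\Omega$. Finally, (12) determines $p$. ∎

### 4.5. Almost all windows have small norm

Put $k=2\lceil\sqrt L\rceil$. Since $\log P\ll L^{5/14}$, we have $P^k=x^{o(1)}$, while $2^k$ exceeds every fixed power of $P$.

Fix $\Omega$. First let $\nu$ be uniformly distributed modulo the product of all primes in $\mathcal P\cup\mathcal Q$. Condition on its residues at $\mathcal Q$, which fixes $A$. Partition the indices according to $p$. The corresponding parts of $\Pi$ are independent. Each index is selected with probability at most $1/p$, because $z\not\equiv0\pmod p$. Lemmas 9 and 10, with $t=L$, give
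$$\mathbb E\operatorname{tr}(\Pi A\Pi)^k\le P^3(C_1L\sqrt{\mathfrak d})^k\tag{13}$$
for an absolute constant $C_1$.

The trace is a sum of at most $P^{3k}$ terms. Each is bounded by $8^k$ and is periodic in $\nu$ with period at most $(2ZP)^k$. All three quantities are $x^{o(1)}$, whereas $M\ge x^{1/10}$. So (13) holds, with an additional error $O(1)$, for the average over the box $|\nu_1|,|\nu_2|\le P^2M$.

Call $\nu$ *bad* if $\|\Pi A\Pi\|>2C_1L\sqrt{\mathfrak d}$ for some shape. By Markov's inequality, the box contains at most $P^{O(1)}M^22^{-k}$ bad vectors.

In a regular window $|\mathbf e|,|\mathbf e'|\le1$. Hence $\nu=(e_1,e_1')$ lies in the box, and $|e_2|,|e_2'|\le N$. A vertex has $\nu\cdot z\ge PM$ with $|z_i|\le P$, so $\max|\nu_i|\ge M/2$. The solutions $(e_2,e_2')$ of $\det(\mathbf e,\mathbf e')=1$ differ by multiples of $\nu$. Thus each $\nu$ arises from $O(N/M)$ bases. Each basis arises from $O(P^2)$ windows, since such a window contains a point $z_1\mathbf e+z_2\mathbf e'$ with $|z_i|\le P$.

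There are therefore at most $XP^{O(1)}2^{-k}$ regular windows with bad $\nu$. Each contributes $O(Z^2P^2)$, so their total is $O(X)$. By (11), the other regular windows contribute $O(L\sqrt{\mathfrak d}\,PXG_J)$. This proves (8), and hence (5).

## 5. Major arcs: proof of (6)

Let $\chi$ be non-exceptional, of modulus at most $R$. By the classical and Vinogradov–Korobov zero-free regions (see [MV, K]), $L(s,\chi)\ne0$ for $\Re s>1-L^{-0.7}$ and $|\Im s|\le x^3$. In a region of half this width and height, the usual Borel–Carathéodory argument gives $1/L(s,\chi)\ll L^{O(1)}$. There the Euler factors at the primes $\ell\le w$ also contribute only $L^{O(1)}$. Perron's formula yields
$$\sum_{m\sim M}\mu(m)1_w(m)\chi(m)m^{it}\ll M\exp(-L^{1/4})\qquad(|t|\le x^2).\tag{14}$$

For $q\le R$, the integers $u,u'$ are coprime to $q$, so we may expand
$$c_q(\Xi)=\sum_{\chi,\chi'\bmod q}\xi_{\chi,\chi'}(a,b)\,\chi(u)\overline{\chi'(u')}.$$
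The coefficients are at most $q$ in absolute value and depend only on $a,b$ modulo $q$.

**Both characters exceptional.** Then $\chi=\chi'$ is real and $q_1\mid q$. The Gauss sums $\tau_\chi(n)=\sum_{j\bmod q}\chi(j)e(jn/q)$ satisfy $|\tau_\chi(n)|\le(q,n)\sqrt{q_1}$ by [MV, Theorem 9.12]. Hence
$$|\xi_{\chi,\chi}(a,b)|=\frac{|\tau_\chi(b)\tau_\chi(-a)c_q(b-a)|}{\varphi(q)^2}\le\frac{q_1(q,a)(q,b)(q,b-a)}{\varphi(q)^2}.$$
The three gcds are pairwise coprime. So the sum of their product over coprime $a,b\le4K$ is $O(K^2\tau(q)^3)$.

For fixed $a$, $b$ and $\Xi$, Cauchy's inequality and (3) give $\sum|f(u)f(u')|\ll XL^3/K$. Also $\sum_n\phi(n)=1$. These terms therefore contribute
$$\ll KXL^3\sum_{q_1\mid q}\frac{q_1\tau(q)^3}{\varphi(q)^2}\ll KXL^3q_1^{-1/2}.$$

**The remaining terms.** By symmetry assume that $\chi$ is non-exceptional. There are at most $R^3$ triples $(q,\chi,\chi')$. It suffices to show that each contributes $O(PXZ^{-A})$ for every fixed $A$, and we may lose factors $Z^{O(1)}$.

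Fix coprime $a_0,b_0$ and the classes of $p,p'$ modulo $q$, so that $\xi_{\chi,\chi'}$ is constant. For fixed $a,b$, each $u$ has $O(1)$ partners $u'$ with $\Xi\ll K$, and conversely. So
$$\sum_{\Xi\ll K}|f(u)f(u')|\ll XL^3.\tag{15}$$
In particular, we may drop the condition $p\ne p'$ at a cost of $XZ^{O(1)}$.

Put $\varrho=\log(bu/au')$, so that $\Xi=au'(e^\varrho-1)-(b-a)$. Write $u'=rs$, and split the ranges of $p,p',r,s$ into intervals of relative length $Z^{-A'}$. In each box choose reference values $a^*,b^*,u^*$ of $a,b,u'$, and put $\Xi^*=a^*u^*\varrho-(b^*-a^*)$.

If $\phi(\Xi)$ or $\phi(\Xi^*)$ is nonzero, then $\varrho\ll1/X$ and $\Xi-\Xi^*\ll KZ^{-A'}$. Since $\phi$ has Lipschitz constant $H^{-2}$, (15) shows that replacing $\Xi$ by $\Xi^*$ costs $PXZ^{O(1)-A'}$ in total. Fix $A'$ large.

By Fourier inversion in $\varrho$, a box now contributes $\int\psi(t)D_1(t)\overline{D_2(t)}\,dt$, where
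$$\psi(t)\ll\frac{\min(1,T^2/t^2)}{KX},\qquad T=\frac{KX}H,\qquad D_1(t)=\sum_p\bar\gamma_bb^{it}\sum_uf(u)\chi(u)u^{it},$$
and $D_2$ is the analogous sum over $p'$ and $u'$. Bound the prime sums trivially and use the mean value theorem. On every interval of length $T$ this gives $\int|D_i|^2\ll P^2X^2Z^{O(1)}$. Thus $\int|\psi||D_2|^2\ll PXZ^{O(1)}$, and the range $|t|>x^2$ is negligible. By Cauchy's inequality it remains to prove, for every fixed $A$, that
$$\int_{|t|\le x^2}|\psi||D_1|^2\,dt\ll PXZ^{O(1)-2A}.$$

The same mean value bound handles the $t$ at which the prime sum in $D_1$ is at most $PZ^{-A}$. Let $\mathcal T$ be the set of the other $t$. Apply the discrete mean value theorem to the $j$th power of the prime sum, with $j=\lceil2L/\log P\rceil$. It shows that a $1$-spaced subset of $\mathcal T$ has at most $L^{O(1)}(2jZ^{2A})^j=x^{o(1)}$ points.

Van der Corput's estimates give $\sum_{n\sim N}n^{it}\ll N/(1+|t|)+N^{1-c}$ for $|t|\le N^{21}$, with an absolute $c>0$. The Halász–Montgomery inequality therefore yields
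$$\int_{\mathcal T}\Bigl|\sum_n\beta_n\chi(n)n^{it}\Bigr|^2dt\ll N(NL+x^{o(1)}N^{1-c})\ll N^2L.$$
With (14), the contribution of $\mathcal T$ is $O(PXL\exp(-2L^{1/4}))$. This is acceptable because $3\eta<1/4$. We have proved (6), and with it Proposition 8.

## 6. Proof of Proposition 7

We first show that, for every block,
$$\|\Delta\|_\gamma^2\ll KxL^{O(1)}\Theta^2.\tag{16}$$

Put $U=x^{1/10}$, $\lambda=(\mu1_w)_{\le U}$ and $\lambda'=-\lambda\log-\lambda*(\Lambda1_w)_{\le U}$. Vaughan's identity, multiplied by $1_w$, reads
$$\Lambda1_w=(\Lambda1_w)_{\le U}+f_1+f_2,$$
where
$$f_1(n)=1_w(n)\sum_{d\mid n}(\lambda_d\log n+\lambda_d'),\qquad f_2=(\mu1_w)_{>U}*\bigl(1_w\cdot(\Lambda_{>U}*1)\bigr).$$
Dyadic decomposition and Proposition 8 give the required bound for $f_2$.

The contour argument used for (14) also gives
$$\sum_d\frac{\lambda_d}d\ll e^{-L^{1/4}},\qquad\sum_d\frac{\lambda_d}d\log\frac Ud=\frac1V+O(e^{-L^{1/4}}).$$
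Put $\psi_d(n)=1_{d\mid n}-1/d$. For $n\le5x$ it follows that $f_1=\Lambda^\sharp+f_3+O(Le^{-L^{1/4}})$, where
$$f_3(n)=1_w(n)\sum_{d\le U^2}(\lambda_d\log n+\lambda_d')\psi_d(n).$$
This error term, the prime powers, and the integers up to $U$ contribute acceptably to (16).

Expand $\|f_3\|_\gamma^2$. By (3), the terms $a=b$ contribute $xL^{O(1)}$. For $a\ne b$, partial summation reduces us to the sums
$$\sum_{h\le Y}1_w(ah+1)1_w(bh+1)\psi_d(ah+1)\psi_{d'}(bh+1),$$
with $Y\le x/K$ and rough $d,d'\le U^2$.

If $(d,d')=1$, split $h$ into classes modulo $dd'$ and apply the fundamental lemma. The main term is the same in every class, so the main terms cancel. What remains is $O(xe^{-\sqrt L}/(Kdd'))$.

If $(d,d')>1$, the conditions $d\mid ah+1$ and $d'\mid bh+1$ are incompatible, because $0<|a-b|<w$. The sum is then $O(x/(Kdd'))$. Over these pairs, $\sum1/(dd')\ll L^2/w$.

Thus $\|f_3\|_\gamma^2\ll KxL^{O(1)}(1/K+1/w)$, and (16) follows.

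For $a\le4K$, the indicator of $a\le x'/h$ is an integral over $\xi\in[0,1]$ of $e(a\xi)$ against a kernel bounded by $\min(4K,1/\|\xi\|)$. Absorb $e(a\xi)$ into $\gamma_a$, apply Cauchy's inequality and (16), and sum over the $O(L^2)$ blocks. This gives
$$\sum_h\tau(h)\Bigl|\sum_{a\in\mathcal A,\ ah\le x'}\Delta(ah+1)\Bigr|\ll xL^{O(1)}\Theta.\tag{17}$$

Finally we use a form of Ramaré's identity. Let $\omega_{\mathcal P}$ and $\omega_{\mathcal Q}$ count distinct prime factors in the two sets. The sum
$$\sum_{k=ak',\ a\in\mathcal A}\bigl(\omega_{\mathcal P}(k')+1\bigr)^{-1}\binom{\omega_{\mathcal Q}(k')+g}g^{-1}$$
lies in $[0,1]$. It equals $1_{\mathcal S}(k)$ unless $k$ is divisible by the square of a prime in $\mathcal P\cup\mathcal Q$, and such $k$ contribute $O(xL^2e^{-L^\eta})$ in all. Putting $h=qk'$ reduces Proposition 7 to (17). ∎

## 7. Progressions and the iterates of $\varphi$

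### Proof of Theorem 5

Take $g=\lfloor\frac\eta2\log L\rfloor$ and $x'=x-1$. Let $\mathcal E$ be the set of $q$ for which the inner sum in Proposition 7 exceeds $x/(qL)$ in absolute value. Then $\sum_{q\in\mathcal E}1/q\ll L^{O(1)}\Theta$, which gives both stated bounds.

Let $x/q\ge\exp(L^{1-\delta})$. The fundamental lemma gives
$$\sum_{qk\le x'}\Lambda^\sharp(qk+1)=\frac{x}{\varphi(q)}(1+O(1/L)).$$
It remains to bound the terms with $k\notin\mathcal S$, for both $\vartheta$ and $\Lambda^\sharp$.

For such $k$, either $\omega_{\mathcal P}(k)=0$ or $2^{g-\omega_{\mathcal Q}(k)}\ge1$. Now $2^{-\omega_{\mathcal Q}(k)}$ is the probability that $k$ has no prime factor in a uniformly random subset of $\mathcal Q$. Let $w\le z\le x/q$. By the upper-bound sieve, the number of $k\le x/q$ outside $\mathcal S$ for which $qk+1$ has no prime factor up to $z$ is
$$\ll\frac x{\varphi(q)\log z}\Bigl(\prod_{\ell\in\mathcal P}\Bigl(1-\frac1\ell\Bigr)+2^g\prod_{\ell\in\mathcal Q}\Bigl(1-\frac1{2\ell}\Bigr)\Bigr)\ll\frac{xL^{-2\delta}}{\varphi(q)\log z},$$
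since $\eta(1-\log2)/2>2\delta$. Take $z=w$ for $\Lambda^\sharp$. Take $z=\exp(L^{1-\delta}/2)$ for $\vartheta$; the primes up to $z$ are negligible. Both contributions are $O(xL^{-\delta}/\varphi(q))$. ∎

### Proof of Corollary 6

We may assume $u\le L^{\delta/2}$. Put $y=x^{1/u}$ and $G=\mu*F$. Then $|G|\le\tau$, and $G$ is supported on integers with no prime factor up to $y$. Below, $d,d_1,d_2$ are such integers. We have
$$\sum_{p\le x}F(p-1)\log p-\sum_{n\le x}F(n)=\sum_{d\le x}G(d)\bigl(\vartheta(x;d,1)-\lfloor x/d\rfloor\bigr).$$
Also $\sum_{d\le x}\tau(d)/d\ll u^2$ and $\varphi(d)=d(1+O(L/y))$.

Put $x_1=x\exp(-L^{1-\delta})$. By Theorem 5, the $d\le x_1$ outside $\mathcal E$ contribute $O(xu^2L^{-\delta})$. Those in $\mathcal E$ contribute $\ll xL\sum_{d\in\mathcal E}\tau(d)/d\ll x/L$, by Cauchy's inequality. The $d>x_1$ contribute at most
$$2\sum_{k\le x/x_1}\ \sum_{d_1\le\sqrt x}\ \sum_{d_2\le x/(kd_1)}\bigl(1+\vartheta(kd_1d_2+1)\bigr).$$
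The upper-bound sieve shows that the innermost sum is $O(x/(\varphi(kd_1)\log y))$. The total is again $O(xu^2L^{-\delta})$. Removing the weight $\log p$ changes the normalized average by $O(1/L)$. ∎

### Proof of Theorem 4

As in [EGPS], let $F$ be the completely additive function with $F(2)=1$ and $F(p)=F(p-1)$ for odd $p$. Induction gives $\log n/\log3\le F(n)\le\log n/\log2$. We have $F(\varphi(n))=F(n)-1_{2\mid n}$, and $\varphi(n)$ is even for $n>2$. Hence $I(n)=F(n)+O(1)$.

Put $\theta=\delta/3$. For every completely additive $G$ with $G(n)\ll\log n$, and for $j=1,2$, we claim that
$$\frac1{\pi(x)}\sum_{p\le x}G(p-1)^j=\frac1x\sum_{n\le x}G(n)^j+O(L^{j-\theta}).\tag{18}$$
Take $u=L^\theta$ and $y=x^{1/u}$. The logarithm of the $y$-smooth part has mean $O(\log y)$ over the integers, and also over the shifted primes by the Brun–Titchmarsh inequality. So deleting that part changes each side by $O(L^{j-\theta})$. Corollary 6 then gives (18).

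Define
$$B(L)=\int_2^{e^L}\sum_{p\le t}F(p)\,\frac{dt}{t^2}=\sum_{p\le x}\frac{F(p)}p+O(1)=\frac1x\sum_{n\le x}F(n)+O(1).$$
Almost everywhere $B'(L)=x^{-1}\sum_{p\le x}F(p)$. So (18) gives $B'=B/L+O(L^{-\theta})$, that is, $(B/L)'\ll L^{-1-\theta}$. Therefore $B/L=c_\varphi+O(L^{-\theta})$ for some $c_\varphi\ge1/\log3$.

Now put $G=F-c_\varphi\log$. Then $\sum_{p\le t}G(p)/p\ll(\log t)^{1-\theta}$ for $t\ge2$. Expanding the square,
$$\frac1x\sum_{n\le x}G(n)^2=\sum_{p\le x}\frac{G(p)^2}p+\sum_{pp'\le x}\frac{G(p)G(p')}{pp'}+O(L)=B_2(L)+O(L^{2-\theta}),$$
where $B_2$ is defined like $B$, with $G^2$ in place of $F$. Since $G(p)=G(p-1)+O(1)$, (18) gives $B_2'=B_2/L+O(L^{1-\theta})$. Hence $(B_2/L)'\ll L^{-\theta}$, and so $B_2\ll L^{2-\theta}$. ∎

## 8. Smooth shifted primes and smooth totients

From now on we use (Z), so $q_1=\infty$.

### Proof of Theorem 1

Let $\mathcal D(v)$ be the set of integers in $(y^{v-1/3},y^{v-1/4}]$ whose prime factors all lie in $(y^{1/3},y]$. Put $h(v)=\sum_{q\in\mathcal D(v)}1/q$. We claim that for fixed $\epsilon>0$, large $y$, and $v_0(\epsilon)\le v\le\log y$,
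$$h(v)\gg_\epsilon\exp\bigl(-v(\log v+\log_2v-1+\epsilon)\bigr).\tag{19}$$

As in Hildebrand's method [Hi], the inequality $\log q\ge\sum_{\ell\mid q}\log\ell$ gives
$$v\,h(v)\ge\frac1{\log y}\sum_{y^{1/3}<\ell\le y}\frac{\log\ell}\ell\,h\Bigl(v-\frac{\log\ell}{\log y}\Bigr).\tag{20}$$
Put $\xi(s)=\log s+\log_2s+\epsilon$ and $h_0(v)=\exp(-\int_3^v\xi(s)\,ds)$. With $\xi=\xi(v-1)$, we have $h_0(v-t)\ge h_0(v)e^{t\xi}$ for $0\le t\le1$. By Mertens' estimate, the right side of (20) with $h_0$ in place of $h$ is at least
$$h_0(v)\Bigl(\int_{1/3}^1e^{t\xi}\,dt+O\Bigl(\frac{e^\xi}{\log y}\Bigr)\Bigr)\ge v\,h_0(v)$$
for $v\ge v_0$, because $e^\xi/\xi\sim e^\epsilon v$.

Take $v_0$ to be an integer. For $v\in[v_0-1,v_0]$, products of $v_0$ primes from $(y^{(v-1/3)/v_0},y^{(v-1/4)/v_0}]$ show that $h(v)\gg_\epsilon1$. Induction in steps of $1/3$ now gives $h\gg_\epsilon h_0$, which proves (19).

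Let $x=y^v$. If $q\in\mathcal D(v)$ and $qk\le x$, then $k<y^{1/3}$. So $qk$ is $y$-smooth and determines $q$.

Suppose first that $v\le(\log L)^{3/2}$. By (19), the exceptional moduli of Theorem 5 have reciprocal sum $o(h(v))$. Applying that theorem at $x$ and $x/2$ gives $\pi^*(x,y)\gg h(v)x/L$, as required.

Now suppose that $(\log L)^{3/2}<v\le L^\delta$. Take $g=\lceil500\,v\log v/\log L\rceil$, which is at most $L^{\eta/10}$. For $q\in\mathcal D(v)$, consider the integers $k=2ak'$ with $a\in\mathcal A$ and $k'$ rough. They are distinct elements of $\mathcal S$. The fundamental lemma in the variable $k'$, together with (2), gives
$$\sum_{k\in\mathcal S,\ x/2<qk\le x}\Lambda^\sharp(qk+1)\gg\frac x{qL^2}\sum_{a\in\mathcal A}\frac1a\ge\frac x{qL^2g^g}.$$

Sum over $q$, and use Proposition 7 to replace $\Lambda^\sharp$ by $\vartheta$. The error is $xL^{O(1)}L^{-\eta g/5}$. It is negligible, because
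$$g^{-g}\ge L^{-\eta g/10},\qquad L^{-\eta g/10}\le v^{-3v},\qquad h(v)\ge v^{-2v},$$
and $v^v$ exceeds every fixed power of $L$. Thus $\pi^*(x,y)\gg xh(v)L^{-3}g^{-g}$. Since $\log L=o(v)$ and $g\log g\ll v(\log v)^2/\log L$, the theorem follows. ∎

### Proof of Theorem 2

The upper bound is (1). For the lower bound put $v=\log u$, so that $v^{200}\le\log y$. Let $\mathcal R$ be the set of primes in $(y^{v-1/v},y^v]$ with $P^+(p-1)\le y$. This interval contains $\gg(\log y)/v$ disjoint dyadic intervals. Theorem 1 gives
$$s:=\sum_{p\in\mathcal R}\frac1p\ge\exp\bigl(-v(\log v+\log_2v-1+r)\bigr),\qquad r=o(1)+O\Bigl(\frac{(\log v)^2}{\log_2y}\Bigr).$$

Let $m$ run over products of $j=\lfloor u/v\rfloor$ distinct primes of $\mathcal R$. Since $j/y\le s/2$,
$$\sum_m\frac1m\ge\Bigl(\frac s{2j}\Bigr)^j\ge\exp\bigl(-u(\log v+\log_2v+r+o(1))\bigr).$$
Each $m$ satisfies $1\le x/m\le y^{2u/v^2}$. By Hildebrand's asymptotic for smooth numbers [Hi], there are at least $(x/m)\exp(-O(u/v))$ integers $m'\le x/m$ that are $y$-smooth. The products $mm'$ are distinct and have $y$-smooth totients. Summing over $m$ proves the theorem. ∎

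## 9. Carmichael numbers: proof of Theorem 3

We make Erdős's original construction [E] rigorous. Put
$$y=(\log x)^{1/5},\qquad v=(\log y)^{1/199},\qquad X=y^v,$$
so that $v=(\log X)^\delta$. Let $\mathcal R$ be the set of primes counted by $\pi^*(X,y)$. Theorem 1 gives $|\mathcal R|\ge Xy^{-o(1)}$. Let
$$Q=\prod_{\ell\le y}\ell^{\lfloor\log X/\log\ell\rfloor},\qquad\text{so that }\log Q\le y^{1+o(1)}.$$
Each $p\in\mathcal R$ satisfies $p-1\mid Q$ and $p\nmid Q$. By Korselt's criterion, a product of two or more distinct primes of $\mathcal R$ that is $1$ modulo $Q$ is a Carmichael number.

**Characters of large order.** By (Z) and the explicit formula, every nonprincipal $\chi$ modulo $Q$ satisfies
$$\sum_{p\le2X}\chi(p)\log p\ll X^{7/8}\log^2(QX)\le X^{9/10}.$$
Put $n=\lfloor y^{1/10}\rfloor$. If $\chi$ has order greater than $n$, it follows that
$$\sum_{p\le2X}\Bigl|\frac1n\sum_{i=1}^n\chi^i(p)\Bigr|^2\log p\ll\frac Xn.$$
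Hence only $O(X/n)=o(|\mathcal R|)$ primes $p\le2X$ have $|1-\chi(p)|\le1/(2n)$.

**Passing to a subgroup.** Start with the group $(\mathbb Z/Q\mathbb Z)^\times$ and the set $\mathcal R$. Whenever a proper subgroup of the current group omits fewer than $|\mathcal R|/(4\log Q)$ of the current primes, pass to it and discard those primes. This happens at most $\log Q/\log2$ times. We end with a group $G$ and a set $\mathcal R'$ of at least $|\mathcal R|/2$ primes whose residues lie in $G$.

Let $\chi$ be a nontrivial character of $G$, and extend it to a character modulo $Q$. If the extension has order at most $n$, then $|1-\chi(p)|\ge1/n$ for at least $|\mathcal R|/(4\log Q)$ primes of $\mathcal R'$. Otherwise the bound for characters of large order applies. In both cases,
$$\sum_{p\in\mathcal R'}|1-\chi(p)|^2\ge|\mathcal R'|\,y^{-3/2}.\tag{21}$$

**A random product.** Put $t=(1-2/v)\log x/\log(2X)=y^{5-o(1)}$. Select each prime of $\mathcal R'$ independently with probability $\theta=t/|\mathcal R'|\le y^6/X$, and let $m$ be the product of the selected primes. Since
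$$|1-\theta+\theta\chi(p)|^2=1-\theta(1-\theta)|1-\chi(p)|^2,$$
(21) gives $|\mathbb E\chi(m)|\le\exp(-ty^{-3/2}/4)\le\exp(-y^3)$ for every nontrivial character of $G$. By orthogonality, $m\equiv1\pmod Q$ with probability at least $1/(2Q)$.

By Chernoff's inequality, the number of selected primes is within $t/v$ of $t$, except with probability at most $2\exp(-t/(3v^2))\le1/(4Q)$. So with probability at least $1/(4Q)$ both properties hold. Then $m$ is a Carmichael number, and $m\le(2X)^{t(1+1/v)}\le x$.

Each such outcome has probability at most $\theta^{t(1-1/v)}$. The number of these Carmichael numbers is therefore at least
$$\frac1{4Q}\Bigl(\frac X{y^6}\Bigr)^{t(1-1/v)}=x^{1-O(1/v)}.$$

Their totients are $y$-smooth, and there are at most $(2\log x)^{\pi(y)}=e^{O(y)}$ such integers up to $x$. So $x^{1-O(1/v)}$ of these Carmichael numbers share one totient. Since $v\asymp(\log_2x)^{1/199}$, the theorem follows. ∎
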